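\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Centralizer algebras of all orders and the completeness of the tensor identities for the exceptional families of Lie algebras}
\author{Claude}
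\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the primary identities of the invariant tensors of the $e_6$ and $e_7$ families imply all others, and so present the centralizer algebras on every tensor power of the defining representation. The same holds for the $f_4$ and $e_8$ families. In each family the identities are inconsistent for all but finitely many values of the parameter. For the $e_8$ family this disproves Deligne's conjecture that a tensor category interpolates the exceptional Lie algebras.
\end{abstract}

\section{Introduction}

Each row of the Freudenthal--Tits magic square is characterized by invariant tensors obeying a few `primary' identities. Their coefficients depend on the dimension $m=1,2,4,8$ of a composition algebra. Cvitanovi\'c's diagrams \cite{Cv} allow one to calculate with these identities alone, with $m$ left free. Two questions then arise: does every relation among the tensors follow from the primary ones, and for which $m$ are the identities consistent?

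We start from the work of MacKay and Taylor \cite{MT}. They derived from the primary identities the Yang--Baxter equation for the rational $R$-matrices of the $e_6$ and $e_7$ series. On the way they described the centralizers of $E_6$ and $E_7$ on $V^{\otimes3}$ as diagram algebras of dimensions $20$ and $35$ (their Theorems 4.5 and 5.3). We extend this description to $V^{\otimes p}$ for every $p$, and to all sixteen entries of the square: \emph{the centralizer algebra is the algebra of diagrams modulo the primary identities, with no further relation.} We also show that, apart from $m=1,2,4,8$ and finitely many rational $m\le0$, the identities force every diagram to vanish. The precise statement is Theorem \ref{main}.

For $g_2$, completeness is due to Kuperberg \cite{Ku}. For $F_4$ it was conjectured by Gandhi, Savage and Zainoulline \cite{GSZ}, who proved that the diagrams span. A different approach to the $e_n$ centralizers, through braid matrices, is in \cite{Wen}. That the $f_4$ and $e_6$ families have only finitely many points was announced by Thurston \cite{Th} and recently established by Westbury \cite{W1}, in both cases by computer. We know of no earlier proof of completeness for $F_4$, $E_6$, $E_7$ or $E_8$, or of finiteness for the last two rows. For the last row Deligne \cite{D96} conjectured, to the contrary, that there is a tensor category for generic $m$; see \cite{MST} for a recent account. Westbury \cite{W2} has carried the uniform decompositions as far as the fifth tensor power. He notes that some constituents there are reducible for particular groups, which conflicts with a literal interpolation but does not decide the consistency of the identities.

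Our method avoids reducing diagrams at all. We enlarge the diagram category by adjoining vectors, and use differential operators to show that no diagram is killed in doing so. With these vectors the classical constructions of Springer, Brown and Faulkner \cite{Sp,Br,Fa} take us from one row to the next, and finally to a composition algebra of dimension $m$. The idea of trivializing an object by faithful extension goes back to Deligne \cite[\S7]{D90}. What is new is the proof that the extensions needed here are faithful, with no assumption of semisimplicity or finiteness.

Section two sets out the identities and the theorem. Section three introduces the technique for quadratic forms and applies it to composition algebras. Sections four, five and six treat the $e_6$ (with the $f_4$), $e_7$ and $e_8$ series.

\section{The magic square and its diagram categories}

\subsection{Tensor categories and generic vectors}

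A \emph{tensor category} will be a $\C$-linear, additive, idempotent-complete symmetric monoidal category in which all objects have duals. It need not be abelian, it may be zero, and its \emph{scalars} $\End(\one)$ may be any commutative $\C$-algebra. A \emph{vector} in $W$ is a morphism $\one\to W$, and $\dim W$ is the trace of the identity. A bilinear form is non-degenerate if it identifies $W$ with its dual. Each finite-dimensional complex vector space $U$ gives a \emph{constant} object $U\otimes\one$. A \emph{faithful extension} of $\cC$ is a faithful linear symmetric monoidal functor from $\cC$ to another tensor category.

Given $W$ in $\cC$, let $\cC[x]$ have the same objects as $\cC$, and morphisms
\[
\Hom_{\cC[x]}(X,Y)=\bigoplus_{k\ge0}\Hom_\cC(S^kW\otimes X,Y),
\]
multiplied as polynomials. The identity of $W$, placed in degree one, is the \emph{generic vector} $x$. Polynomials can be polarized and differentiated by the usual rules, and a multilinear identity holds in $\cC$ exactly when it holds for generic vectors. All calculations with vectors below are meant in this sense. A sum over dual bases denotes a contraction of legs, and never an actual choice of basis.

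We shall also take quotients by tensor ideals, and extend the scalars, each time completing again under idempotents. Adjoining a root of a monic polynomial is faithful, since the new scalars are free over the old. Inverting a scalar kills exactly the morphisms annihilated by one of its powers.

\subsection{The primary identities}

The rows of the square, for $m=1,2,4,8$, are
\[
(a_1,a_2,c_3,f_4),\quad(a_2,a_2\times a_2,a_5,e_6),\quad(c_3,a_5,d_6,e_7),\quad(f_4,e_6,e_7,e_8),
\]
and each is named after its last entry. For any $m\in\C$ we define four kinds of \emph{system} in a tensor category.

An \emph{$f_4$-system} is an object $V$ with a non-degenerate symmetric form $(\,,)$ and a symmetric trilinear form $(x*y,z)$, such that
\begin{equation}\label{f4}
\dim V=3m+2,\qquad\tr(z\mapsto x*z)=0,\qquad(x*x,x*x)=\tfrac23(x,x)^2.
\end{equation}

An \emph{$e_6$-system} is an object $V$ with symmetric trilinear forms $d$ on $V$ and $d^*$ on $V^*$. Define $x\times y\in V^*$ by $\la x\times y,z\ra=d(x,y,z)$, and put $x^\#=\frac12x\times x$ and $N(x)=\frac16d(x,x,x)$. Use the same notation, with $N^*$, for $\xi\in V^*$. We require
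\begin{gather}
\dim V=3m+3,\qquad\tr\big(z\mapsto\xi\times(x\times z)\big)=(m+2)\la\xi,x\ra,\label{e6a}\\
x^{\#\#}=N(x)x,\qquad\xi^{\#\#}=N^*(\xi)\xi.\label{e6b}
\end{gather}
Up to normalization, (\ref{e6b}) is Freudenthal's identity \cite[Lemma 4.3]{MT}.

An \emph{$e_7$-system} is an object $V$ with a non-degenerate skew form $\la\,,\ra$ and a symmetric four-linear form $q$. Define operators by
\[
\la t_{xy}z,w\ra=q(x,y,z,w),\qquad\sigma_{xy}z=\la x,z\ra y+\la y,z\ra x,\qquad D_{xy}=t_{xy}+\sigma_{xy}.
\]
We require $\dim V=6m+8$ and
\begin{gather}
q(D_{xy}z,z,z,z)=0,\label{e7a}\\
-\tr(t_{xy}t_{zw})=2(m+2)q(x,y,z,w)+2(m+3)\la\sigma_{xy}z,w\ra.\label{e7b}
\end{gather}
Up to normalization, these are the identities of Brown and Cvitanovi\'c \cite[Lemmas 5.2 and 5.1]{MT}.

An \emph{$e_8$-system} is a Lie algebra $V=\g$ with a non-degenerate invariant symmetric form such that, with $h=3m+6$,
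\begin{equation}\label{e8}
\begin{gathered}
\tr(\ad x)^2=2h(x,x),\qquad\tr(\ad x)^4=(h+6)(x,x)^2,\\
(h+6)\dim\g=2(5h-6)(h+1).
\end{gathered}
\end{equation}

For $m=1,2,4,8$ the defining representations of the four rows are complex systems of these kinds \cite{Cv,Ok}. We call them \emph{standard}. The automorphism group $G$ of a standard system is reductive, and its Lie algebra is the corresponding entry of the square. For $m=8$ it is the simply connected group $F_4$, $E_6$, $E_7$ or $E_8$.

\subsection{Completeness}

Fix a row, and let $\cD(m)$ be the tensor category freely generated by a system. Its morphisms between tensor products of $V$ and $V^*$ are linear combinations of diagrams in the defining tensors, with crossings and closed components allowed, modulo the identities above applied anywhere in a diagram. Call $m\in\C$ \emph{admissible} unless it is a rational number $\le0$.

\begin{theorem}\label{main}
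For each of the four rows the following hold.
\begin{enumerate}
\item[(i)] For $m=1,2,4,8$, evaluation on the standard system is an equivalence $\cD(m)\to\operatorname{Rep}G$. In particular $\End_{\cD(m)}(V^{\otimes p})\cong\End_G(V^{\otimes p})$ for every $p$.
\item[(ii)] For every other admissible $m$, $\cD(m)=0$.
\item[(iii)] There is a non-zero $P\in\Q[m]$ such that the identities, with $m$ an indeterminate, imply $P(m)\,\mathrm{id}_\one=0$. Thus $\cD(m)\neq0$ for only finitely many $m\in\C$.
\end{enumerate}
\end{theorem}

We deduce this from the following property.

\begin{definition}
A series \emph{splits} if, whenever $m$ is admissible and a non-zero tensor category contains a system, we have $m\in\{1,2,4,8\}$, and the system becomes isomorphic in some faithful extension to a constant system depending only on $m$.
\end{definition}

\begin{lemma}\label{deduce}
Theorem \ref{main} holds for any series which splits.
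\end{lemma}

\begin{proof}
Part (ii) is immediate. For (iii) take $m$ transcendental. The empty diagram is then a linear combination of finitely many instances of the identities. These have coefficients in $\Q[m]$, so the combination may be chosen over $\Q(m)$, and we clear denominators.

Now let $m\in\{1,2,4,8\}$. Any complex system becomes isomorphic to the given constant one over a non-zero commutative $\C$-algebra, and hence over $\C$ by the Nullstellensatz. So all complex systems are isomorphic to the standard one. Let $F:\cD(m)\to\cC'$ be a faithful extension in which the universal system is constant. Then $F$ is isomorphic to evaluation followed by $U\mapsto U\otimes\one$, so evaluation is faithful.

Fullness follows by a standard argument (compare \cite{Sch}). Count the inverse of the bilinear form, where there is one, among the defining tensors. The systems on the vector space $V$ are then the solutions of polynomial equations, and they form a single orbit $GL(V)/G$, which is therefore closed. A $G$-invariant tensor defines an equivariant regular map on this orbit. Since $GL(V)$ is reductive, the map extends to an equivariant polynomial in the defining tensors. By Weyl's first fundamental theorem for $GL(V)$, this polynomial is a combination of diagrams. Finally, $V$ is a faithful representation of the reductive group $G$, so each irreducible is a summand of a tensor product of copies of $V$ and $V^*$.
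\end{proof}

From now on $m$ is admissible and the category is non-zero.

\section{The classical case}

\subsection{Quadratic forms}

The basic device is the following.

\begin{lemma}\label{adjoin}
Let $F(x)$ be a scalar polynomial on $W$, homogeneous of positive degree. Suppose that a differential operator $\partial$ with constant coefficients satisfies $\partial F^s=b(s)F^{s-1}$, with $b(s)\in\C^\times$ for all $s\ge1$. Then some faithful extension contains a vector at which $F$ takes any prescribed value in $\C^\times$.
\end{lemma}

\begin{proof}
If $\phi$ is a morphism of $\cC$ and $F^s\phi=0$, then applying $\partial^s$ gives $\phi=0$. So $\cC\to\cC[x][F^{-1}]$ is faithful. Adjoin a root of $F$ and rescale $x$.
\end{proof}

For example, let $W$ have dimension $n\in\C$ and a non-degenerate symmetric form, and put $Q(x)=\frac12(x,x)$. Then
\begin{equation}\label{lap}
\nabla^2Q^s=s(n+2s-2)Q^{s-1}.
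\end{equation}
So a vector with $Q=1$ can be adjoined faithfully unless $n\in\{0,-2,-4,\dots\}$.

\subsection{Composition algebras}

A composition algebra is an object $A$ with such a form and a unital product satisfying $Q(ab)=Q(a)Q(b)$; see \cite{ER} for the categorical setting. Put $\bar a=(a,1)1-a$, and write $L_a$ for left multiplication. We use these standard facts:
\[
L_a^*=L_{\bar a},\qquad L_aL_{\bar b}+L_bL_{\bar a}=(a,b),\qquad\overline{ab}=\bar b\bar a,
\]
and the associator is alternating. If $B$ is a non-degenerate unital subalgebra, $a,b\in B$ and $w\in B^\perp$, then $aw\in B^\perp$ and
\begin{equation}\label{cd}
aw=w\bar a,\qquad a(bw)=(ba)w.
\end{equation}
If also $Q(w)=1$, then $B\oplus Bw$ is the Cayley--Dickson double of $B$. The proofs in \cite[Ch.~1]{SV} use only polarization and non-degeneracy, and so apply here. The first half of the next proof is a version of the argument of Rost \cite{Ro}.

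\begin{lemma}[after Hurwitz and Rost]\label{hurwitz}
If a composition algebra $A$ has dimension $m$, then $m\in\{1,2,4,8\}$. In a faithful extension $A$ is the constant Cayley--Dickson algebra of that dimension.
\end{lemma}

\begin{proof}
Let $\sum e_i\otimes e_i$ be twice the inverse of the form. For an operator $T$ put $\psi(T)=\sum\bar e_i(Te_i)$ and $\chi(T)=\sum e_i(Te_i)$. Then $\psi(1)=m$, $\chi(1)=2-m$ and $\overline{\psi(T)}=\psi(T^*)$. For $x$ orthogonal to $1$, commuting $L_x$ to the left gives
\[
\psi(L_xT)=2Tx+x\chi(T),\qquad\chi(L_xT)=-2Tx+x\psi(T).
\]
So for $x,y,z$ orthogonal to $1$,
\begin{gather*}
\psi(L_z)=(4-m)z,\qquad\psi(L_yL_z)=2zy+(m-2)yz,\\
\psi(L_xL_yL_z)=2y(zx)-2x(zy)+(4-m)x(yz).
\end{gather*}
The antisymmetrization of $L_xL_yL_z$ is self-adjoint, so its image $(8-m)\operatorname{Alt}x(yz)$ is self-conjugate. The conjugate of $\operatorname{Alt}x(yz)$ is $\operatorname{Alt}(xy)z$. Hence $A$ is associative if $m\neq8$. In that case $[L_y,L_z]=L_{[y,z]}$, and applying $\psi$ gives $(m-4)[y,z]=0$. If $m\ne4$ as well, then $A$ is commutative, so $\psi(L_z)=mz$ and $(m-2)z=0$. If $m\ne2$ too, then $A=\one$ and $m=1$.

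Start from the subalgebra $B$ spanned by $1$. While $\dim B<m$, the dimension of $B^\perp$ is a positive integer, so by (\ref{lap}) we may adjoin a unit vector in $B^\perp$ and double. We arrive at a constant $B$ of dimension $m$, and must show that $B^\perp=0$. For $m=1$ this was shown above. Otherwise let $w\in B^\perp$ be generic and $a,b,c\in B$. By (\ref{cd}), commutativity gives $(a-\bar a)w=0$ for $m=2$, and associativity gives $[a,b]w=0$ for $m=4$. For $m=8$, both $((ab)c)w$ and $(a(bc))w$ equal $c(b(aw))$. In each case an invertible element of $B$ annihilates $w$, so $w=0$.
\end{proof}

\section{The $e_6$ series}

Our aim is to find a composition algebra inside an $e_6$-system. We need two polarizations of (\ref{e6b}),
\begin{align}
x^\#\times(x\times y)&=N(x)y+\la x^\#,y\ra x,\label{p1}\\
(x\times y)^\#+x^\#\times y^\#&=\la x^\#,y\ra y+\la y^\#,x\ra x,\label{p2}
\end{align}
and its consequence $N^*(x^\#)=N(x)^2$.

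\begin{lemma}
A vector $u$ with $N(u)=1$ can be adjoined faithfully.
\end{lemma}

\begin{proof}
Take $\partial=\frac16d^{*abc}\partial_a\partial_b\partial_c$. Since $\partial_aN=x^\#_a$, and $d^{*abc}d_{abe}=(m+2)\delta^c_e$ by (\ref{e6a}),
\begin{align*}
\partial N^s&=s\big[(s-1)(s-2)+\tfrac32(m+2)(s-1)+\tfrac12(m+1)(m+2)\big]N^{s-1}\\
&=s(s+m)(s+\tfrac m2)N^{s-1}.
\end{align*}
Now apply Lemma \ref{adjoin}.
\end{proof}

\begin{lemma}[Springer]\label{springer}
Given $u$, there is a non-degenerate symmetric form $(\,,)$ identifying $V^*$ with $V$ and $d^*$ with $d$, such that $u^\#=u$, $(u,u)=3$ and $u\times x=(u,x)u-x$.
\end{lemma}

\begin{proof}
Put $T=\la u^\#,x\ra$, $\theta x=Tu^\#-u\times x$ and $\theta'\xi=\la\xi,u\ra u-u^\#\times\xi$. Both maps are symmetric, and $\theta u=u^\#$. By (\ref{p1}) and its dual they are mutually inverse. By (\ref{p1}) and (\ref{p2}),
\[
(\theta x)^\#=T^2u-T(x+Tu)+\big(Tx+\la x^\#,u\ra u-u^\#\times x^\#\big)=\theta'(x^\#).
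\]
So $(x,y)=\la\theta x,y\ra$ has the stated properties.
\end{proof}

The next step is to diagonalize a generic vector.

\begin{lemma}\label{frame}
In a faithful extension there are orthonormal vectors $e_1,e_2,e_3$ with sum $u$, such that $e_i^\#=0$ and $e_i\times e_j=e_k$ for $\{i,j,k\}=\{1,2,3\}$.
\end{lemma}

\begin{proof}
Let $x$ be generic in $u^\perp$, which has dimension $3m+2$, and put $p=\frac12(x,x)$, $N=N(x)$. For any $y$ we have $(u,y^\#)=\frac12\big((u,y)^2-(y,y)\big)$. Taking $y=x$ and $y=x^\#$ gives $(u,x^\#)=-p$ and $(x^\#,x^\#)=p^2$. Taking $\xi=u$ in (\ref{e6a}) gives $\tr(z\mapsto x\times z)=0$. So on $u^\perp$,
\[
\nabla N=x^\#+\tfrac13pu,\qquad(\nabla N,\nabla N)=\tfrac23p^2,\qquad\nabla^2N=0.
\]
The discriminant $\Delta=4p^3-27N^2$ therefore satisfies $(\nabla\Delta,\nabla\Delta)=72p^2\Delta$ and $\nabla^2\Delta=36(m+1)p^2$, whence
\[
\nabla^2(p^a\Delta^s)=a(3m+2a+12s)p^{a-1}\Delta^s+36s(2s+m-1)p^{a+2}\Delta^{s-1}.
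\]
Suppose that $p^a\Delta^s\phi=0$, with $\phi$ independent of $x$ and $s\ge1$. Applying $p\nabla^2$ gives $p^{a+3}\Delta^{s-1}\phi=0$. Eventually a power of $p$ kills $\phi$, and then $\phi=0$ by (\ref{lap}). So $\Delta$ can be inverted faithfully. Adjoin also the roots $\lambda_1,\lambda_2,\lambda_3$ of $\lambda^3-p\lambda-N$, and call the resulting ring of scalars $R$.

Equation (\ref{p1}) with $y=u$ gives $x\times x^\#=px-Nu$. Thus all products and inner products of $u,x,x^\#$ are known in terms of $p$ and $N$. They agree with those of
\[
(1,1,1),\qquad(\lambda_1,\lambda_2,\lambda_3),\qquad(\lambda_2\lambda_3,\lambda_3\lambda_1,\lambda_1\lambda_2)
\]
in $R^3$, with the usual inner product and the cubic form $\alpha_1\alpha_2\alpha_3$. The determinant of these three vectors has square $\Delta$, so they form a basis. Let the $e_i$ be the combinations of $u,x,x^\#$ corresponding to the coordinate vectors.
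\end{proof}

\begin{lemma}[Peirce decomposition]\label{peirce}
The orthogonal complement of the $e_i$ is an orthogonal sum $A_1\oplus A_2\oplus A_3$, with $\dim A_i=m$. With $Q(a)=\frac12(a,a)$ and $a_i\in A_i$,
\begin{equation}\label{det}
N\Big(\sum\alpha_ie_i+\sum a_i\Big)=\alpha_1\alpha_2\alpha_3-\sum\alpha_iQ(a_i)+d(a_1,a_2,a_3).
\end{equation}
For $\{i,j,k\}=\{1,2,3\}$ we have $a_i\times a_j\in A_k$ and $Q(a_i\times a_j)=Q(a_i)Q(a_j)$.
\end{lemma}

\begin{proof}
The self-adjoint operators $\pi_iy=-e_i\times y$ preserve the complement, and there sum to $1$. Equation (\ref{p1}) with $x=e_i+e_j$ gives $\pi_k(1-\pi_k)=0$. As $\pi_i+\pi_j$ is also idempotent, $\pi_i$ and $\pi_j$ anticommute, and so $\pi_i\pi_j=0$. Let $A_i$ be the image of $\pi_i$. Then (\ref{e6a}) with $x=\xi=e_i$ reads $2+\dim A_i=m+2$.

Equation (\ref{p2}) with $(x,y)=(e_i,a_i)$ gives $a_i^\#=-Q(a_i)e_i$. This proves (\ref{det}) and $a_i\times a_j\in A_k$. The same equation with $(x,y)=(a_i,a_j)$ gives the last claim.
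\end{proof}

We can now prove

\begin{theorem}\label{te6}
The $e_6$ series splits.
\end{theorem}

\begin{proof}
By (\ref{lap}) we may adjoin $a_0\in A_1$ and $b_0\in A_2$ with $Q=1$. The map $a_0\times{}:A_2\to A_3$ and its adjoint both preserve $Q$, so it is an invertible isometry. So is $b_0\times{}:A_1\to A_3$. The rule
\[
(a\times b_0)(a_0\times b)=a\times b
\]
makes $A=A_3$ a composition algebra of dimension $m$, with unit $a_0\times b_0$. When all three $A_i$ are identified with $A$, the last term of (\ref{det}) is $(a_1a_2,a_3)$. So $d$, the bilinear form and $d^*$ are given by fixed formulae in terms of $A$, and Lemma \ref{hurwitz} finishes the proof.
\end{proof}

\begin{corollary}\label{tf4}
The $f_4$ series splits.
\end{corollary}

\begin{proof}
Let $V_0$ be an $f_4$-system, and put $x^\natural=\frac12x*x$, $p=\frac12(x,x)$, $N_0=\frac13(x^\natural,x)$. Differentiating (\ref{f4}) gives $x*x^\natural=\frac23px$. Differentiating this along $x^\natural$ gives $x^{\natural\natural}=N_0x-\frac13px^\natural$. The Laplacian of (\ref{f4}) gives $\tr(z\mapsto x*(x*z))=(m+\frac43)(x,x)$.

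Form the orthogonal sum $V=\one u\oplus V_0$ with $(u,u)=3$, identify $V^*$ with $V$, and set $N(\alpha u+x)=\alpha^3-\alpha p+N_0$. Then
\[
(\alpha u+x)^\#=(\alpha^2-\tfrac13p)u-\alpha x+x^\natural,
\]
and substitution of the three identities verifies (\ref{e6a}) and (\ref{e6b}). The conclusions of Lemma \ref{springer} already hold. The remaining steps make $V$ constant with $u=e_1+e_2+e_3$, and hence make $V_0=u^\perp$ constant.
\end{proof}

\begin{remark}
After rescaling, the $F_4$ category of \cite{GSZ} is a quotient of $\cD(8)$ through which evaluation factors. Their faithfulness conjecture therefore follows from Theorem \ref{main}(i).
\end{remark}

\section{The $e_7$ series}

We now find an $e_6$-system inside an $e_7$-system. Let $sp(V)$ be the object of operators $A$ with $\la Az,w\ra$ symmetric. It contains $t_{xy}$, $\sigma_{xy}$ and $D_{xy}$, and its members satisfy $\tr(A\sigma_{zw})=-2\la Az,w\ra$. So (\ref{e7b}) is equivalent to
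\begin{equation}\label{DD}
\tr(D_{xy}D_{zw})=-2(m+4)\la D_{xy}z,w\ra,
\end{equation}
while (\ref{e7a}) says that $q$ is invariant under $D_{xy}$. Write $T=t_{xx}$, $x^3=Tx$ and $q=q(x)=\la x^3,x\ra$.

\begin{lemma}\label{cube}
We have $D_{x^3x}=0$, $Tx^3=-qx$, $D_{x^3x^3}=3qD_{xx}$, $q(x^3)=9q^3$ and
\[
3T^2y=-qy+2\la x,y\ra x^3-2\la x^3,y\ra x.
\]
\end{lemma}

\begin{proof}
Since $\la D_{ab}y,z\ra=\la D_{yz}a,b\ra$, the first identity restates (\ref{e7a}). Applying it to $x$ gives the second. Its polarization is $D_{x^3y}+3D_{Ty,x}=0$. Setting $y=x^3$ gives the third identity, and hence $(x^3)^3=-9q^2x$ and the fourth. Applying the polarized identity to $x$, and using $t_{x^3x}=-\sigma_{x^3x}$, gives the last.
\end{proof}

\begin{lemma}\label{bq}
A vector $x$ with $q(x)=-12$ can be adjoined faithfully.
\end{lemma}

\begin{proof}
Raise indices by $\la a,\cdot\ra\mapsto a$, and let $\partial=q^{abcd}\partial_a\partial_b\partial_c\partial_d$. The left side of (\ref{e7b}) is $q^{cd}{}_{xy}q_{cdzw}$, and a further contraction gives
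\[
q_x{}^{bcd}q_{zbcd}=-6(m+3)(2m+3)\la x,z\ra.
\]
These formulae and Lemma \ref{cube} evaluate the five kinds of term in $\partial q^s$. In the table $(s)_j=s(s-1)\cdots(s-j+1)$.
\[
\begin{array}{l|l|l}
\text{coefficient}&\text{contraction of $q^{abcd}$ with}&\text{value}\\\hline
256\,(s)_4\,q^{s-4}&q_{axxx}q_{bxxx}q_{cxxx}q_{dxxx}&9q^3\\
1152\,(s)_3\,q^{s-3}&q_{axxx}q_{bxxx}q_{cdxx}&(6m+16)q^2\\
432\,(s)_2\,q^{s-2}&q_{abxx}q_{cdxx}&4(m^2+5m+7)q\\
384\,(s)_2\,q^{s-2}&q_{axxx}q_{bcdx}&6(m+3)(2m+3)q\\
24\,s\,q^{s-1}&q_{abcd}&12(m+3)(2m+3)(3m+4)
\end{array}
\]
Their sum is
\[
\partial q^s=288\,s(2s+m+1)(2s+2m+1)(2s+3m+2)\,q^{s-1},
\]
and Lemma \ref{adjoin} applies.
\end{proof}

For $m=1,2,4,8$ this is the known $b$-function \cite{Ki}. What matters here is that it follows from the primary identities.

\begin{lemma}[after Brown]
If $q(x)=-12$, there are vectors $e,f$ with $\la e,f\ra=1$ and $D_{ee}=0=D_{ff}$, and a decomposition
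\[
V=\one e\oplus V_-\oplus V_+\oplus\one f
\]
on whose summands $H=D_{ef}$ acts as $-3,-1,1,3$. The objects $V_\pm$ are dual and have dimension $3m+3$.
\end{lemma}

\begin{proof}
Put $y=x^3/6$, $e=\frac12(x-y)$ and $f=\frac12(x+y)$. Then $\la x,y\ra=2$, and Lemma \ref{cube} gives $D_{xy}=0$ and $D_{yy}=-D_{xx}$. Hence $D_{ee}=D_{ff}=0$ and $H=\frac12D_{xx}$, so that $Hx=3y$ and $Hy=3x$. On the complement of $e$ and $f$ we have $H=\frac12T$, and $H^2=1$ by Lemma \ref{cube}. The form is $H$-invariant, so it pairs the two eigenobjects, which therefore have equal dimension.
\end{proof}

\begin{theorem}\label{te7}
The $e_7$ series splits.
\end{theorem}

\begin{proof}
Let $a,b,c\in V_+$ and $\alpha,\beta,\gamma\in V_-$, paired by $\la a,\alpha\ra$. By $H$-invariance $q$ has only five kinds of non-zero component. From $D_{ee}=0$ and $Ha=a$, two of them are
\[
q(e,e,f,f)=-2,\qquad q(e,f,a,\alpha)=\la a,\alpha\ra.
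\]
Two more define trilinear forms,
\[
q(e,a,b,c)=-2d(a,b,c),\qquad q(f,\alpha,\beta,\gamma)=-2d^*(\alpha,\beta,\gamma).
\]
With the corresponding products $\times$, the operators $E_a=\frac12D_{ea}$ and $F_\alpha=\frac12D_{f\alpha}$ act by
\[
\begin{array}{lllll}
E_a:&f\mapsto a,&b\mapsto a\times b,&\beta\mapsto\la a,\beta\ra e,&e\mapsto0,\\
F_\alpha:&e\mapsto-\alpha,&\beta\mapsto-\alpha\times\beta,&b\mapsto-\la b,\alpha\ra f,&f\mapsto0.
\end{array}
\]
Invariance of $q$ under $E_a$, evaluated on $(f,b,\alpha,\beta)$, gives the fifth component:
\[
q(a,b,\alpha,\beta)=2\la\alpha\times\beta,a\times b\ra-\la a,\alpha\ra\la b,\beta\ra-\la a,\beta\ra\la b,\alpha\ra.
\]
Invariance under $E_b$, evaluated on $(b,b,b,\alpha)$, now reads
\[
3\big(16\la b^{\#\#},\alpha\ra-12N(b)\la b,\alpha\ra\big)-12N(b)\la b,\alpha\ra=0.
\]
Thus $b^{\#\#}=N(b)b$. Replacing $(e,f)$ by $(f,-e)$ gives the dual identity. Finally, (\ref{DD}) gives $\tr(E_aF_\alpha)=-(m+4)\la a,\alpha\ra$, while the displayed actions give
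\[
\tr(E_aF_\alpha)=-2\la a,\alpha\ra-\tr\big(b\mapsto\alpha\times(a\times b)\big).
\]
This proves (\ref{e6a}). So $V_+$ is an $e_6$-system with the same $m$. It determines $\la\,,\ra$ and $q$ by the formulae above, and Theorem \ref{te6} applies.
\end{proof}

\section{The $e_8$ series}

Here we adjoin a pair of long root vectors. They are not generic, so Lemma \ref{adjoin} has to be replaced.

Let $\sum X_i\otimes X_i$ be the inverse of the form, put $G_i=\ad X_i$, and sum over repeated indices. The Jacobi identity and the first equation of (\ref{e8}) give
\begin{equation}\label{cas}
G_iG_i=2h,\qquad G_iG_jG_i=hG_j,\qquad G_iG_jG_lG_iG_j=0.
\end{equation}
The second follows from $[G_i,[G_i,G_j]]=2hG_j$. For the third, use $[X_i,X_j]\otimes[X_i,X_j]=-2hX_i\otimes X_i$ to write the left side as
\[
G_iG_jG_lG_jG_i+\tfrac12[G_i,G_j]G_l[G_i,G_j]=h^2G_l-h^2G_l.
\]
Identify $a\otimes b$ with the operator $z\mapsto(b,z)a$, and put $\Omega w=-G_iwG_i$. Then $\Omega(x\otimes x)=-(\ad x)^2$.

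\begin{lemma}\label{quad}
We have
\begin{equation}\label{square}
\tr\big((\ad x)^2(\ad y)^2\big)=(m+4)\big((x,x)(y,y)+2(x,y)^2\big)-(m+2)([x,y],[x,y]).
\end{equation}
Equivalently, $(\Omega-2)(\Omega+m+4)w=(m+4)(\tr w)\,1$ for symmetric operators $w$.
\end{lemma}

\begin{proof}
Take the part of the quartic identity in (\ref{e8}) of degree two in each of $x$ and $y$. Eliminate $\tr(\ad x\ad y)^2$ by means of $\tr[\ad x,\ad y]^2=2h([x,y],[x,y])$. The second form, for $w=x\otimes x$ and paired with $y\otimes y$, is the first.
\end{proof}

Call $x$ \emph{extremal} if $(\ad x)^2z=-2(x,z)x$ for generic $z$, that is, if
\[
K(x):=(2-\Omega)(x\otimes x)
\]
vanishes. Expanding $(\ad x)^2[u,z]$ then gives Premet's identity (see \cite{CSUW}),
\begin{equation}\label{premet}
[[x,u],[x,z]]=(x,u)[x,z]-(x,z)[x,u]-(x,[u,z])x.
\end{equation}

Let $I$ be the tensor ideal of $\cC[x]$ generated by $K(x)$. Let $\rho_i$ be differentiation along $[x,X_i]$, so that $\rho_i(x,z)=(x,G_iz)$. The $\rho_i$ represent $\g$, and preserve $I$ because $K$ is equivariant. On $\g$-valued polynomials define $\Lambda=G_i\rho_i$. It obeys
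\begin{equation}\label{leib}
\Lambda(\psi s)=\psi\Lambda s+[[\nabla\psi,x],s].
\end{equation}
Polynomials may carry further legs, which take no part in the calculation and are suppressed. Put
\[
\Pi_k=(\Lambda+2h+2k-2)(\Lambda+h+k)(\Lambda+m+4).
\]
The gradient does not preserve $I$, but the next lemma shows that $\Pi_k\nabla$ does. For complex simple Lie algebras, fourth-order operators lowering the degree on the minimal nilpotent orbit were found by Astashkevich and Brylinski \cite{AB}. We need a construction which uses only (\ref{e8}).

\begin{lemma}\label{descend}
If $\varphi\in I$ is homogeneous of degree $k+1$, then $\Pi_k\nabla\varphi\in I$.
\end{lemma}

\begin{proof}
We work modulo $I$, with $\g$-valued polynomials of degree $k$. Let $\mathcal N_0$ consist of those of the form $\psi x$. Let $\mathcal N_1$ be spanned by $\mathcal N_0$ and the $[x,v]$ with $(x,v)\equiv0$.

The polynomial $\varphi$ is a sum of terms $\psi\tr(wK(x))$, with $w$ a constant symmetric operator, whose legs may be contracted with suppressed legs of $\psi$. Put $w'=(2-\Omega)w$ and $s=w'x$, so that $\tr(wK(x))=(s,x)$. Then $\nabla\varphi$ is congruent to a sum of terms $2\psi s$. We apply the three factors of $\Pi_k$ in turn.

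First, $\rho_i(s,x)\equiv0$ gives $[x,s]\equiv0$. By Lemma \ref{quad},
\[
\Lambda s=(\Omega w')x=-(m+4)\big(s+(\tr w)x\big).
\]
Also $[[\nabla\psi,x],s]\equiv-[x,[\nabla\psi,s]]$, and $(x,[\nabla\psi,s])\equiv0$. So $(\Lambda+m+4)(\psi s)\in\mathcal N_1$ by (\ref{leib}).

Second, let $(x,v)\equiv0$, and let $M$ be the derivative of $v$, so that $Mx=(k-1)v$. By (\ref{cas}),
\[
\Lambda[x,v]=-h[x,v]+[X_i,[x,M[x,X_i]]].
\]
For $M=u\otimes z$ the last term is $[[x,u],[x,z]]$. By linearity and (\ref{premet}), in general it equals $[x,M^*x]-[x,Mx]$ modulo $\mathcal N_0$. Now $\rho_i(x,v)\equiv0$ says that $[x,v+M^*x]\equiv0$. Hence $(\Lambda+h+k)[x,v]\in\mathcal N_0$.

Third, $\Lambda x=-2hx$ and $[[\nabla\psi,x],x]\equiv-2(k-1)\psi x$ for $\psi$ of degree $k-1$. So $\Lambda+2h+2k-2$ kills $\mathcal N_0$.
\end{proof}

\begin{lemma}\label{lower}
Let $y$ be extremal and $\mu=(x,y)$. For $k\ge0$, with derivatives taken in $x$,
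\begin{align}
\Pi_k\nabla\mu^{k+1}&=(k+1)(4k+2h-2)(3k+h)(2k+m+4)\,\mu^ky,\label{l1}\\
\big(X_a,\Pi_k\nabla((x,X_a)\mu^k)\big)&=\tfrac23(k+h-1)(2k+h+1)(3k+2h)(6k+5h-6)\,\mu^k.\label{l2}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{leib}), $\Lambda(\mu^ky)=2k\mu^ky$, which gives (\ref{l1}). For (\ref{l2}) put $r=k-1$ and $\ell=h+r$. The gradient is $\mu^kX_a+k\mu^r(x,X_a)y$, so define $a_j$ and $b_j$ by
\[
(X_a,\Lambda^j(\mu^kX_a))=a_j\mu^k,\qquad\big(X_a,\Lambda^j(\mu^r(x,X_a)y)\big)=b_j\mu^k.
\]
The $b_j$ are needed only for $k\ge1$. From $(x,G_iy)(x,G_iy)=2\mu^2$ we get $\rho_i\rho_i\mu^k=2k\ell\mu^k$. Together with $\tr(G_iG_jG_l)=h([X_i,X_j],X_l)$ this gives
\[
a_0=\dim\g,\qquad a_1=0,\qquad a_2=4hk\ell,\qquad a_3=-2h^2k\ell.
\]

For the $b_j$ write $\Lambda=A+B$, where the derivative acts on the factor $(x,X_a)$ in $A$ and on the factor $\mu^r$ in $B$. On the initial expression $B$ acts as $2r$. So $b_0=1$ and $b_{j+1}=2rb_j+\{(A+B)^jA\}$, where braces denote the contribution of a word. By (\ref{cas}) the contributions are as follows.
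\[
\begin{array}{l|l|l}
\text{word}&\text{contraction}&\text{multiple of }\mu^k\\\hline
A&(x,G_iG_iy)\,\mu^r&2h\\
AA&(x,G_jG_iG_jG_iy)\,\mu^r&2h^2\\
BA&(x,G_iG_jG_iy)\,\rho_j\mu^r&2hr\\
AAA&(x,G_lG_jG_iG_lG_jG_iy)\,\mu^r&0\\
BAA&(x,G_jG_iG_lG_jG_iy)\,\rho_l\mu^r&0\\
ABA&(x,G_lG_iG_lG_jG_iy)\,\rho_j\mu^r&2h^2r\\
BBA&(x,G_i\Lambda^2(\mu^rG_iy))&2hr^2+4hr+4r^2
\end{array}
\]
Only the last line needs more argument. It vanishes for $r=0$. For $r\ge1$ put
\[
U_i=\mu^rG_iy,\qquad U_i'=\mu^{r-1}(x,G_iy)y,\qquad W_i=\mu^{r-1}(y,X_i)[y,x].
\]
Then (\ref{leib}) and (\ref{premet}) give $\Lambda U=r(U+U'+W)$, and (\ref{cas}) gives $\Lambda W=-hW$. Differentiating $\Lambda(\mu^ry)=2r\mu^ry$ in $y$ along $G_iy$ gives $\Lambda(U+rU')=2r(U+rU')$. Therefore
\[
\Lambda^2U=(r-1)\Lambda U+2r(U+rU')-hrW.
\]
The contraction $(x,G_i\,\cdot\,)$ sends $U_i,U'_i,W_i$ to $2h\mu^k,2\mu^k,-2\mu^k$, and the last line follows.

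We obtain $b_1=2\ell$, $b_2=2\ell(2r+h)$ and $b_3=2\ell r(4r+3h+2)$. The sums $s_j=a_j+kb_j$ are then
\[
s_0=\dim\g+k,\quad s_1=2k\ell,\quad s_2=2k\ell(2r+3h),\quad s_3=2k\ell(4r^2+3hr+2r-h^2).
\]
Now $\Pi_k=(\Lambda+2\ell)(\Lambda+\ell+1)(\Lambda+\frac13(h+6))$. Replacing $\Lambda^j$ by $s_j$, and using the value of $(h+6)\dim\g$ in (\ref{e8}), gives
\[
\tfrac23\ell\big[36k^3+(72h-18)k^2+(47h^2-15h-18)k+2h(h+1)(5h-6)\big].
\]
This factorizes as in (\ref{l2}).
\end{proof}

As a check, the ratio of the constants in (\ref{l2}) and (\ref{l1}) agrees with the ratio of dimensions of successive Cartan powers of $\g$ given by Landsberg and Manivel \cite{LM}. For $e_8$ and $k=1$ it is $27000/248$.

\begin{corollary}\label{pair}
Extremal vectors $e,f$ with $(e,f)=1$ can be adjoined faithfully.
\end{corollary}

\begin{proof}
Work in $\cC[x,y]$ modulo $K(x)$ and $K(y)$. By Lemma \ref{descend}, $\Pi_k\nabla$ is well defined there on polynomials of degree $k+1$ in $x$. The constants in Lemma \ref{lower} are non-zero because $m$ is admissible.

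Suppose that $\mu^{k+1}\phi=0$ for a morphism $\phi$ of $\cC$. Then $\mu^ky\,\phi=0$ by (\ref{l1}). By the symmetry between $x$ and $y$, also $\mu^kx\,\phi=0$. Then $\mu^k\phi=0$ by (\ref{l2}). The ideal has no part of degree zero, so by induction $\phi=0$ in $\cC$. Thus $\mu$ can be inverted faithfully, and we take $e=x$, $f=y/\mu$.
\end{proof}

The remaining step is the familiar five-term grading \cite{Fa}.

\begin{theorem}\label{te8}
The $e_8$ series splits.
\end{theorem}

\begin{proof}
Take $e,f$ as in Corollary \ref{pair}. With $H=[e,f]$ they span a non-degenerate copy of $sl_2$, and $(H,H)=2$. On its orthogonal complement, $E=\ad e$ and $F=\ad f$ have square zero. The $sl_2$ relations then give $EFE=E$ and $FEF=F$, so $EF$ and $FE$ are orthogonal idempotents. Hence
\[
\g=\one f\oplus\bar V\oplus(\one H\oplus\kk)\oplus V\oplus\one e,
\]
with $H$-weights $-2,\dots,2$. Here $\kk$ is a subalgebra centralizing $sl_2$, and $u\mapsto\bar u=[f,u]$ is an isomorphism $V\to\bar V$ with inverse $E$. The equation $\tr(\ad H)^2=4h$ gives $\dim V=2h-4=6m+8$.

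For $u,v\in V$ put $\la u,v\ra=(\bar u,v)$, a non-degenerate skew form. By invariance,
\begin{equation}\label{br}
[u,v]=\la u,v\ra e,\qquad[\bar u,\bar v]=-\la u,v\ra f,\qquad[\bar u,v]=-\tfrac12\la u,v\ra H-\tfrac12\delta_{uv},
\end{equation}
with $\delta_{uv}\in\kk$. Applying $F$ to the first equation shows that $\delta_{uv}$ is symmetric. Let $D_{uv}\in sp(V)$ be its action on $V$. The Jacobi identity for $\bar u,v,w$ reads
\[
D_{uv}w-D_{uw}v=\la u,w\ra v-\la u,v\ra w+2\la v,w\ra u=\sigma_{uv}w-\sigma_{uw}v.
\]
So $q(u,v,w,z)=\la(D_{uv}-\sigma_{uv})w,z\ra$ is totally symmetric. It is invariant under $\kk$, which gives (\ref{e7a}).

For $a,b\in\kk$, invariance of the form and (\ref{square}) with $(x,y)=(H,a)$ give respectively
\begin{equation}\label{kform}
(a,\delta_{uv})=-2\la[a,u],v\ra=\tr_V(a\,\sigma_{uv}),\qquad\tr_V(ab)=(m+4)(a,b).
\end{equation}
Together these give (\ref{DD}). So $V$ is an $e_7$-system with the same $m$.

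It remains to recover $\g$ from $V$. Let $\delta:sp(V)\to\kk$ send $\sigma_{uv}$ to $\delta_{uv}$. By (\ref{kform}), $\delta(b|_V)=(m+4)b$. Hence $\kk$ is identified with the image of the idempotent $\sigma_{uv}\mapsto D_{uv}/(m+4)$ on $sp(V)$. Its bracket is the commutator, and its form is $\tr_V/(m+4)$. With (\ref{br}) and the action of $sl_2$, this determines $\g$ and its form by fixed formulae, and Theorem \ref{te7} applies.
\end{proof}

Theorem \ref{main} now follows from Lemma \ref{deduce}, Corollary \ref{tf4} and Theorems \ref{te6}, \ref{te7} and \ref{te8}.

\begin{corollary}
No non-zero rigid symmetric monoidal category, linear over the field $\Q(m)$ of rational functions, contains a Lie algebra satisfying (\ref{e8}). In particular the interpolating category conjectured in \cite{D96} does not exist.
\end{corollary}

\begin{proof}
The polynomial of Theorem \ref{main}(iii) is invertible in $\Q(m)$. Deligne's category is linear over $\Q(\lambda)$, where $\lambda=-6/h$. It contains a Lie algebra of the dimension in (\ref{e8}), with non-degenerate Killing form, which we normalize as in (\ref{e8}). The symmetric square of this Lie algebra is $\one\oplus Y_2\oplus Y_2^*$, and $\Omega$ has eigenvalues $-2h$, $2$ and $-(m+4)$ on the summands. This gives the second form of Lemma \ref{quad}. Setting $y=x$ in (\ref{square}) then gives the quartic identity.
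\end{proof}

\section{Concluding remarks}

Every relation among the invariant tensors of the sixteen standard systems, whatever its rank and order, is a consequence of the primary identities. In particular every closed diagram can be evaluated with them, and every six-legged $E_6$ or $E_7$ diagram can be reduced to the bases of \cite{MT}. The formal $R$-matrices of that paper make sense for general $m$. However, for admissible $m$, any realization of their tensors in a non-zero tensor category becomes a standard one after faithful extension.

Our argument does not determine which rational $m\le0$ occur, and such values do behave differently. At $m=0$, for example, $V=\one\oplus U$ with $N(\alpha,u)=\alpha Q(u)$ is an $e_6$-system for any quadratic object $U$ of dimension two, including the superspace $\C^{4|2}$. Nor does the argument supply a practical rewriting algorithm, or the polynomial $P$. Westbury \cite{W1} has computed such polynomials for the first two rows, and it would be interesting to have them for the other two.

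\end{document}
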